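\documentclass[letterpaper,12pt,oneside]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{lema}{Lemma}
\newtheorem{teor}{Theorem}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Qb{\overline{\mathbb{Q}}}
\def\ba{\boldsymbol{\alpha}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\gr}{gr}

\title{A subexponential bound for the zero--multiplicity of linear recurrence sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a non--degenerate linear recurrence sequence of order $k$ has at most $\exp(Ck^{2/3}(\log k)^4)$ zeros if its terms are rational or if its characteristic roots are simple. We deduce a bound of the same size for the number of progressions in the Skolem--Mahler--Lech theorem over $\Q$, where the exponent $2/3$ cannot be replaced by any number less than $1/2$.
\end{abstract}

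\emph{Key words and phrases:} zero--multiplicity of linear recurrences, Skolem--Mahler--Lech theorem, heights, product theorem.

\emph{Mathematics Subject Classification 2020}: 11B37, 11D61, 11J87

\section{Introduction}

The Fibonacci sequence, extended to all integer indices, vanishes only once. Its analogue of order $k$, in which each term is the sum of the $k$ preceding ones, vanishes much more often: Garc\'ia, G\'omez and Luca \cite{GGL} proved that it has exactly $k(k-1)/2$ zeros when $k\ge4$. It is natural to ask how many zeros an arbitrary recurrence of order $k$ can have.

Let ${\bf u}=(u_n)_{n\in\Z}$ be a nonzero sequence of complex numbers with $u_{n+k}=a_1u_{n+k-1}+\cdots+a_ku_n$ for all $n$, where the \emph{order} $k$ is as small as possible. Then
\[
u_n=\sum_{\alpha}P_\alpha(n)\alpha^n,
\]
where $\alpha$ runs over the distinct roots of $z^k-a_1z^{k-1}-\cdots-a_k$ and $P_\alpha$ is a polynomial of degree less than the multiplicity of $\alpha$. The sequence is \emph{simple} if all these multiplicities are $1$. It is \emph{non--degenerate} if no quotient of two distinct roots is a root of unity. By the Skolem--Mahler--Lech theorem, the set $\mathcal Z({\bf u})=\{n\in\Z:u_n=0\}$ is a finite union of points and arithmetic progressions. It is finite when ${\bf u}$ is non--degenerate, and its cardinality is then the \emph{zero--multiplicity} of ${\bf u}$.

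In this paper, we bound the zero--multiplicity of rational sequences and of simple sequences by a subexponential function of the order.

\section{The main results}

\subsection{Zero--multiplicity}

Schlickewei \cite{Schl} bounded the zero--multiplicity over a number field in terms of the order and the degree of the field. Schmidt \cite{Schmidt} found the first bound depending only on the order. It is triply exponential, and Amoroso and Viada \cite{AV11} lowered it to $\exp\exp(70k)$. For simple sequences, the bound $\exp((6k)^{3k})$ of Evertse, Schlickewei and Schmidt \cite{ESS} was improved to $(8k)^{4k^5}$ in \cite{AV09}. The known lower bounds are quadratic in $k$ (see \cite{BB,GGL}). We know of no published upper bound of the form $\exp(o(k))$, even for sequences of integers. The recent work on the decidability of the Skolem problem (see \cite{Bac}) bounds the size of the zeros in terms of the coefficients, and is not used here.

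\begin{teor}\label{T1}
There is an absolute constant $C$ such that every non--degenerate linear recurrence sequence ${\bf u}$ of order $k\ge2$ satisfies the following.
\begin{enumerate}
\item[$(i)$] If ${\bf u}$ is simple, then $\#\mathcal Z({\bf u})\le\exp\big(Ck^{2/3}(\log k)^4\big)$.
\item[$(ii)$] If the terms of ${\bf u}$ lie in a number field of degree $D$, then, whatever the multiplicities of the roots,
\[
\#\mathcal Z({\bf u})\le D^3\exp\big(Ck^{2/3}(\log k)^4\big).
\]
\end{enumerate}
\end{teor}

\subsection{The number of progressions}

Let $A(k)$ be the least integer such that the zero set of every rational linear recurrence sequence of order at most $k$, degenerate or not, is a union of at most $A(k)$ points and arithmetic progressions. Theorem \ref{T1} places $\log A(k)$ between two powers of $k$ with exponents in $(0,1)$.

\begin{teor}\label{T2}
As $k\to\infty$, we have
\[
(1+o(1))\sqrt{k\log k}\le\log A(k)\ll k^{2/3}(\log k)^4 .
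\]
\end{teor}

We do not determine the exact exponent. Nor do we remove the dependence on $D$ for multiple roots, or decide whether the zero--multiplicity is polynomial in $k$.

The proof of Theorem \ref{T1} runs as follows. A large set of zeros contains two large clusters which are far apart. On passing to one of them, the space of sequences with the given roots that vanish there becomes bigger. The usual gap principle gains one dimension at each step, which leads to an exponential bound. We show that a space of dimension $c$ gains on average about $c^{1/3}$ dimensions per step. The point is that many steps with gain at most $e$ produce very good approximations inside one fixed space of dimension about $e$. To exclude them we need an approximation lemma whose constants are only singly exponential in that dimension.

\section{Preliminary results}

\subsection{Heights}

We write $\sum_v$ for the sum over the places of a number field $\mathbb K$ containing the data, with weights $[\mathbb K_v:\Q_v]/[\mathbb K:\Q]$. Each $|\cdot|_v$ extends a usual absolute value of $\Q$, and $\|\cdot\|_v$ is the maximum norm. A nonzero vector has height $h(x)=\sum_v\log\|x\|_v\ge0$, and $h(\alpha)=h((1,\alpha))$. The height of a polynomial is that of its vector of coefficients. The height of a subspace $V\subseteq\Qb^n$ is that of its Pl\"ucker vector. Implied constants are absolute. We use the following known facts.

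\begin{enumerate}
\item[(H1)] We have $h(V^\perp)=h(V)$. If $V$ is spanned by vectors, or cut out by linear forms, of heights $h_1,\ldots,h_s$, then $h(V)\le\sum h_i+n\log n$. Suppose that a set $B$ of coordinates determines the vectors of $V$. Then Cramer's rule expresses the other coordinates in terms of these, the coefficients being quotients of Pl\"ucker coordinates with a common denominator. Hence $V$ has a basis of vectors of height at most $h(V)$, and
\[
\|x\|_v\le C_v\max_{i\in B}|x_i|_v\quad(x\in V),\qquad C_v\ge1,\qquad \sum_v\log C_v\le h(V)+\log n.
\]
In particular, sums, intersections and coordinate projections of subspaces of height at most $\eta$ have height at most $n^{O(1)}(1+\eta)$.

\item[(H2)] (Absolute Siegel lemma; Zhang, see \cite[Lemme 4.7]{DP}.) The space $V$ has a basis whose heights add up to at most $h(V)+O(n\log 2n)$.

\item[(H3)] Every nonzero vector $x$ has a nonzero multiple with $\|x\|_v\le1$ at the finite places and $\log\|x\|_v\le h(x)+1$ at the infinite ones. This follows from the finiteness of the class group and the unit theorem, on extracting roots.

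\item[(H4)] (See \cite{Zhang}.) On a product of projective spaces, give $\mathcal L=\mathcal O(d_1,\ldots,d_m)$, with $d_j\ge1$, the metrics defined by the maximum norms. The associated height $h_{\mathcal L}$ of effective cycles is additive and nonnegative. If a form $g$ of multidegree $(d_j)$ with $M$ monomials does not vanish on the irreducible variety $V$, then
\[
h_{\mathcal L}(V\cdot\operatorname{div}g)\le h_{\mathcal L}(V)+(h(g)+\log M)\deg_{\mathcal L}V.
\]
For $V$ in a single projective space, put $\hat h(V)=h_{\mathcal O(1)}(V)/((\dim V+1)\deg V)$. This is $0$ for the whole space. By Zhang's theorem on successive minima, the points of height at most $(\dim V+1)\hat h(V)+1$ are Zariski dense in $V$. For $V=\prod V_j$, we have
\begin{gather*}
\deg_{\mathcal L}V=\frac{(\dim V)!}{\prod(\dim V_j)!}\prod_j d_j^{\dim V_j}\deg V_j,\\
h_{\mathcal L}(V)=(\dim V+1)\deg_{\mathcal L}V\sum_jd_j\hat h(V_j).
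\end{gather*}

\item[(H5)] (Faltings' product theorem \cite{Faltings}, in the form of \cite[Theorem 1]{Evertse}.) Let $g\ne0$ be a form of multidegree $(d_j)$ on a product of $m\ge2$ projective spaces, of total dimension $n$. Let $\Sigma_\sigma$ be the set where $g$ has \emph{index} at least $\sigma$, that is, where $\partial^\nu g=0$ whenever $\sum_j|\nu_j|/d_j<\sigma$. Let $0<\epsilon\le1$ and assume that $d_j/d_{j+1}\ge(2mn/\epsilon)^n$ for all $j$. Then every common irreducible component of $\Sigma_\sigma$ and $\Sigma_{\sigma+\epsilon}$ is a product of subvarieties of the factors.

\item[(H6)] Let $\beta\ne0$ have degree $d$ and not be a root of unity. Then $h(\beta)\gg d^{-2}$ (Dobrowolski \cite{Dob}), and the arguments of the conjugates of $\beta$ have discrepancy $O((h(\beta)+d^{-1}\log2d)^{1/3})$ (Mignotte \cite{Mig}).
\end{enumerate}

\subsection{An approximation lemma}

Let $Y\subseteq\Qb^p$ be a subspace of dimension $r\ge1$. Let $\mathcal S$ be the ring of polynomial functions on $Y$, which is generated by the coordinates $x_1,\ldots,x_p$. We say that a homogeneous ideal $I$ is \emph{centered} at $y\in Y\setminus\{0\}$ if it vanishes at $y$ and every linear form $z$ with $z(y)\neq0$ is a non--zero--divisor modulo $I$.

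\begin{lema}\label{half}
Let $I$ be centered at $y$, and let $z$ be a linear form with $z(y)\ne0$. If $d\ge2r^2$ and $t=\lceil d/(2r)\rceil$, then $\dim z^t(\mathcal S/I)_{d-t}\ge\frac12\dim(\mathcal S/I)_d$.
\end{lema}

\begin{proof}
View $\mathcal S$ as a polynomial ring in $r$ variables, and consider the monomials outside an initial ideal of $I$. Let each of them with exponent $a$ and degree $s$ give mass $a_i/s$ to its quotient by the $i$th variable. Each monomial of degree $s-1$ receives at most $(s+r-1)/s$. Therefore $\dim(\mathcal S/I)_s/\dim\mathcal S_s$ is non--increasing in $s$, and
\[
\frac{\dim(\mathcal S/I)_{d-t}}{\dim(\mathcal S/I)_d}\ge\Big(1-\frac td\Big)^{r-1}\ge\frac12 .
\]
Multiplication by $z^t$ is injective, and the lemma follows.
\end{proof}

Fix $\delta,\tau\in(0,1]$. For each place $v$, fix $\gamma_v\ge0$ and $\omega_v\in[0,1]^p$. Assume that almost all $\gamma_v$ vanish, that $\sum_v\gamma_v=1$, and that the $\omega_v$ take at most $T$ values. For $N>0$, put
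\[
h_N(y)=\sum_v\max_i\big(\log|y_i|_v+N\gamma_v\omega_{v,i}\big)\ge0 .
\]
Let $\mu(I,d,\omega)$ be the largest mean value of $\min\{\tau,\langle\omega,a\rangle/d\}$ over a family of monomials $x^a=x_1^{a_1}\cdots x_p^{a_p}$ forming a basis of $(\mathcal S/I)_d$. We call $y$ \emph{$N$--exceptional} if
\[
h_N(y)\le N\Big(\sum_v\gamma_v\,\mu(I,d,\omega_v)-\delta\tau\Big)
\]
for all $I$ centered at $y$ and all $d\ge2r^2$. Twisted heights and weights of this kind are familiar from the work of Evertse and Ferretti \cite{EF08,EF13}.

\begin{lema}\label{roth}
Put $m=\lceil8\delta^{-2}\log4T\rceil$ and $Q=(2pT/(\delta\tau))^{C_1}$, where $C_1$ is a large absolute constant. If
\[
N_1\ge Q^{mr}(1+h(Y))\qquad\text{and}\qquad N_{j+1}\ge Q^{mr}N_j\quad(1\le j<m),
\]
then there are no points $y_1,\ldots,y_m$ such that each $y_j$ is $N_j$--exceptional.
\end{lema}

The proof follows the descent on products of subvarieties due to Faltings \cite{Faltings} and Faltings and W\"ustholz \cite{FW}. We arrange it so that each lost dimension costs a single factor $Q$.

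\begin{proof}
Suppose that such points exist. Let $P=(y_1,\ldots,y_m)\in\mathbb P(Y)^m$, $n=m(r-1)$ and $\eta_0=(1+h(Y))/N_1$. We use $r$ of the $x_i$ as coordinates on $Y$, and $\partial^\nu$ denotes a divided derivative in these coordinates. For a product $V=\prod V_j$ of irreducible varieties, put
\[
\eta(V)=\eta_0+\sum_j\hat h(V_j)/N_j,\qquad\Phi(V)=\eta(V)\prod_j\deg V_j .
\]
Choose $V\ni P$ of least dimension with $\Phi(V)\le Q^{n-\dim V}\eta_0$. This is possible because the whole space qualifies. Then $\eta:=\eta(V)\le Q^{-m}$. Let $d_j=\lceil\Delta/N_j\rceil$, where $\Delta$ is so large that all terms which are $o(\Delta)$ are smaller than $\eta\Delta$.

\emph{Step 1: thickening.} Let $I_j(\epsilon)$ be the ideal generated by the forms whose derivatives of order at most $\epsilon d_j$ vanish on $V_j$. It is centered at $y_j$. Put $R(\epsilon)=\bigotimes_j(\mathcal S/I_j(\epsilon))_{d_j}$. A form $f$ is zero in $R(\epsilon)$ exactly when $\partial^\nu f$ vanishes on $V$ for all $\nu$ with $|\nu_j|\le\epsilon d_j$.

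Let $\epsilon_0=\delta\tau/8$. Counting the conditions at $P$ alone gives $\dim R(\epsilon_0/2)\ge(\epsilon_0/4)^n\dim R(\epsilon_0)$. So there are $\epsilon'<\epsilon$ in $[\epsilon_0/2,\epsilon_0]$ such that
\[
\dim R(\epsilon')\ge\tfrac12\dim R(\epsilon),\qquad \kappa:=\epsilon-\epsilon'\gg\epsilon_0^2/(n+1).
\]
Write $R=R(\epsilon)$ and $\mu_j(\omega)=\mu(I_j(\epsilon),d_j,\omega)$.

\emph{Step 2: the auxiliary form.} For each of the weights $\omega$, take monomial bases of the factors of $R$ which attain the $\mu_j(\omega)$. Call a member $x^{a_1}\otimes\cdots\otimes x^{a_m}$ of the product basis \emph{$\omega$--good} if
\[
\sum_j\langle\omega,a_j\rangle/d_j\ge\sum_j\mu_j(\omega)-m\delta\tau/4 .
\]
By Hoeffding's inequality, the proportion of members which are not good is at most $\exp(-m\delta^2/8)\le1/(4T)$. Let $\mathcal E$ be the space of families $(f_\omega)$ such that $f_\omega$ is a combination of $\omega$--good monomials and all the $f_\omega$ are equal in $R$. It embeds in $R$, and $\dim\mathcal E\ge\frac34\dim R$.

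By (H4), the dual of $R$ is spanned by functionals $f\mapsto\partial^\nu f(z)$ with $z\in V$ and $h(z_j)\le r\hat h(V_j)+1$. The values of such a functional on the monomials form a vector of height at most
\[
\sum_jd_j\big(h(z_j)+h(Y)+\log2r\big)\ll r\eta\Delta .
\]
So $\mathcal E$ is defined by at most $T\dim R$ equations of this height. By (H2), it contains more than $\frac12\dim R$ independent vectors of height $O(Tr\eta\Delta)$. One of them, say $(f_\omega)$, is nonzero in $R(\epsilon')$.

\emph{Step 3: vanishing at $P$.} Let $|\nu_j|\le\epsilon d_j$ for all $j$. The number $\xi=\partial^\nu f_\omega(P)$ does not depend on $\omega$. At the place $v$ we estimate it by means of $f_{\omega_v}$. Differentiation removes at most $\epsilon d_j$ factors from $x^{a_j}$, so it lowers $\langle\omega_v,a_j\rangle$ by at most $\epsilon d_j$. If $\xi\ne0$, we obtain
\begin{align*}
0=\sum_v\log|\xi|_v&\le O(Tr\eta\Delta)+\sum_jd_jh_{N_j}(y_j)\\
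&\qquad-\Delta\Big(\sum_v\gamma_v\sum_j\mu_j(\omega_v)-\frac{m\delta\tau}4-m\epsilon\Big)\\
&\le\big(O(Tr\eta)-m\delta\tau/2\big)\Delta<0 .
\end{align*}
Hence $\xi=0$.

Now take $\partial^\nu f_\omega$, with $|\nu_j|\le\epsilon'd_j$, which does not vanish on $V$. Restore its multidegree by multiplying it by powers of coordinates which do not vanish at $P$. We get a form $g$ of multidegree $(d_j)$ and height $O(Tr\eta\Delta)$ which does not vanish on $V$ and has index at least $\kappa$ at $P$. In particular, $\dim V>0$.

\emph{Step 4: a smaller product.} Let $\kappa'=\kappa/(n+1)$, and let $\Sigma_\sigma$ be as in (H5). Choose nested components through $P$ of the sets $V\cap\Sigma_{i\kappa'}$, for $1\le i\le n+1$. Their dimensions are less than $n$, so two consecutive ones coincide. This gives a common component $V'\ni P$ of $V\cap\Sigma_\sigma$ and $V\cap\Sigma_{\sigma+\kappa'}$, for some $\sigma>0$.

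In the same way, choose nested components containing $V'$ of the sets $\Sigma_{\sigma+i\kappa'/n}$, for $0\le i\le n$. By (H5), one of them is a product. So the product of the projections $V_j'$ of $V'$ lies in $V\cap\Sigma_\sigma$, and therefore $V'=\prod V'_j$.

\emph{Step 5: its height.} Let $s_j=\dim V_j-\dim V_j'$ and $s=\sum s_j\ge1$. The derivatives defining $\Sigma_\sigma$, with their multidegrees restored as above, have index at least $\kappa'$ along $V'$. Intersect $V$ successively with $s$ integer combinations $g_1,\ldots,g_s$ of them, keeping only the components which contain $V'$. Coefficients of size at most $\deg_{\mathcal L}V$ suffice to make each intersection proper, so $h(g_i)\ll Tr\eta\Delta$. We end with a cycle $\iota V'$, and (H4) gives
\begin{equation}\label{bezout}
\iota\deg_{\mathcal L}V'\le\deg_{\mathcal L}V,\qquad \iota\,h_{\mathcal L}(V')\ll nTr\eta\Delta\deg_{\mathcal L}V .
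\end{equation}

Here $\iota$ is the Hilbert--Samuel multiplicity of $(g_1,\ldots,g_s)$ in $\mathcal O_{V,V'}$ (see \cite[\S7.1]{Fulton}). Let $\mathfrak p_j$ be the ideal of $V_j'$ in $V_j$. By Taylor's formula, $(g_1,\ldots,g_s)^t$ lies in the sum of the ideals $\prod\mathfrak p_j^{b_j}$ with $\sum b_j/d_j\ge t\kappa'$. The module $\mathfrak p_j^b/\mathfrak p_j^{b+1}$ has generic rank at least the number of monomials of degree $b$ in $s_j$ variables. Comparing colengths as $t\to\infty$, we get $\iota\ge\prod(\kappa'd_j)^{s_j}$. By the formula for degrees in (H4),
\[
\frac{\iota\deg_{\mathcal L}V'}{\deg_{\mathcal L}V}\ge\Big(\frac{\kappa'}n\Big)^s\prod_j\frac{\deg V_j'}{\deg V_j}.
\]
With \eqref{bezout} and the formula for heights, this gives $\Phi(V')\ll nTr(n/\kappa')^s\Phi(V)$. Thus $\Phi(V')\le Q^s\Phi(V)$, which contradicts the choice of $V$.
\end{proof}

\subsection{Clusters of zeros}

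From now on, $k$ exceeds a suitable absolute constant and $q=k^{C_0}$. The exponents in the expressions $k^{O(1)}$ below do not depend on $C_0$, and we take $C_0$ to be an absolute constant much larger than all of them.

Fix nonzero algebraic numbers, called roots, no quotient of two of which is a root of unity. Give them multiplicities with sum at most $k$. A \emph{sequence} will mean $\sum P_\alpha(n)\alpha^n$, with $P_\alpha\in\Qb[n]$ of degree less than the multiplicity of $\alpha$. The roots of a sequence are those with $P_\alpha\ne0$.

In the \emph{simple case}, when all multiplicities are $1$, we put $\lambda(N)=1$ and call every finite set $Z\subset\Z$ \emph{admissible}. Otherwise we put $\lambda(N)=\log2N$, and call a finite set $Z$ admissible if
\begin{equation}\label{adm}
Nh(\alpha/\alpha')\ge q\lambda(N)
\end{equation}
for all roots $\alpha\ne\alpha'$ and all positive differences $N$ of elements of $Z$. We may translate or reverse the index $n$, and divide all roots by one of them.

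\begin{lema}\label{small}
In the simple case, suppose that a nonzero sequence vanishes on a finite set $Z$, and that all quotients of its roots have height at most $H$. Then $\#Z\le k^{O(1)}(1+H\diam Z)$.
\end{lema}

\begin{proof}
We may assume that $H>0$ and that $1$ is a root of the sequence. It suffices to show that $M=100k^2$ zeros cannot lie in $[0,\epsilon/H]$, where $\epsilon=k^{-20}$.

Suppose that they do. For a complex embedding $\sigma$, let $z_\alpha\in\mathbb C^M$ be the unit vector with entries $M^{-1/2}\sigma(\alpha)^n/|\sigma(\alpha)|^n$, where $n$ runs over these zeros. Apply (H6) to the numbers $(\alpha/\alpha')^{n-n'}$, whose heights are at most $\epsilon$. It shows that the mean over $\sigma$ of $\sum_{\alpha\ne\alpha'}|\langle z_\alpha,z_{\alpha'}\rangle|^2$ is at most $k^2(1/M+O(\epsilon^{1/7}))\le1/50$. The mean of $\sum_{\alpha,n}|\log|\sigma(\alpha)^n||$ is at most $2kM\epsilon$.

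So for some $\sigma$ the first sum is at most $1/4$ and the second is at most $4kM\epsilon$. The Gram matrix of the $z_\alpha$ then has all eigenvalues at least $1/2$, and the nearby vectors $M^{-1/2}(\sigma(\alpha)^n)_n$ are linearly independent. This is a contradiction.
\end{proof}

\begin{lema}\label{lac}
Suppose that a nonzero sequence vanishes at positive integers $n_1,\ldots,n_M$ with $n_{i+1}\ge2n_i$, and that $\{0,n_1,\ldots,n_M\}$ is admissible. Then $M\le\exp(O((\log k)^2))$.
\end{lema}

\begin{proof}
Let $L(p)$ be the supremum of $M$ for sequences with at most $p$ terms $n^j\alpha^n$. Since $L(1)=0$, it suffices to prove that $L(p)\le k^{O(1)}(1+L(\lfloor p/2\rfloor))$ for $p\le k$.

Let $x(n)$ be the vector of these terms. For some $b\ge1$, the $\lceil M/k\rceil-1$ vectors $x(n_i)$ following $x(n_b)$ lie in the span of $x(n_1),\ldots,x(n_b)$. We shall bound the number of these following indices. Take a nonzero linear form $\sum a_ix_i$ of minimal support which vanishes on that span, and discard the other coordinates. By minimality, the span becomes the hyperplane $Y:\sum a_ix_i=0$. If only one root remains, this equation has at most $k$ solutions $n$. So assume that at least two roots remain.

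Let $\alpha_i$ be the root in the $i$th coordinate, and put
\[
l_{i,v}=\log|\alpha_i|_v,\quad\rho_v=\max_il_{i,v}-\min_il_{i,v},\quad\Gamma=\sum_v\rho_v>0,\quad\gamma_v=\rho_v/\Gamma .
\]
When $\rho_v>0$, put $\tilde\omega_{v,i}=(\max_jl_{j,v}-l_{i,v})/\rho_v$. The other places play no role. By the product formula, $\theta=\sum_v\gamma_v\tilde\omega_{v,i}$ does not depend on $i$. Let $\tau=1$ and $\delta=1/(24k^3)$. Obtain $\omega_v$ by rounding the entries of $\tilde\omega_v$ down to multiples of $\delta$. Then $m$ and $\log Q$ in Lemma \ref{roth} are $k^{O(1)}$. Using \eqref{adm} for the factors $n^j$, we have
\begin{equation}\label{tw}
1+h(Y)\le k^{O(1)}(1+n_b\Gamma),\qquad h_{n\Gamma}(x(n))\le(\theta+\delta)n\Gamma
\end{equation}
for each of our indices $n$.

There is a gap of length at least $1/k$ between the entries of $\tilde\omega_v$. Let $z_v$ be the part of $\sum a_ix_i$ above the gap. On $Y$ it equals minus the part below the gap. Call $n$ \emph{bad} if $\sum_{v:\,z_v(x(n))=0}\gamma_v>1/2$. Some $z_v$ vanishes at half of the bad indices, and one of its two expressions has at most $p/2$ terms. So there are at most $2L(\lfloor p/2\rfloor)$ bad indices.

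We claim that $x(n)$ is $n\Gamma$--exceptional if $n$ is not bad. Let $I$ be centered at $x(n)$, and let $d$ and $t$ be as in Lemma \ref{half}. Let $\mathcal P$ be the convex hull of the mean exponent vectors, divided by $d$, of the monomial bases of $(\mathcal S/I)_d$. Fix $v$ with $z_v(x(n))\ne0$. Let $F^\xi$ and $F_\xi$ be the spans in $(\mathcal S/I)_d$ of the monomials of $\tilde\omega_v$--weight at least $\xi$ and at most $\xi$, respectively. Take a basis adapted to both filtrations, and let $\xi^+$ and $\xi^-$ be the two levels of a basis element. The means of $\xi^+/d$ and $\xi^-/d$ are the maximum and the minimum of $\langle\tilde\omega_v,\cdot\rangle$ on $\mathcal P$.

The space $\sum_\xi(F^{\xi+s}\cap F_\xi)$ is spanned by the basis elements with $\xi^+-\xi^-\ge s$. For $s=0$ it contains every monomial. For $s=t/k$ it contains $z_v^t(\mathcal S/I)_{d-t}$, because of the two expressions for $z_v$. By Lemma \ref{half}, the maximum and the minimum differ by at least $1/(4k^2)$.

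As $\dim\mathcal P\le k-1$, the maximum of a linear function on $\mathcal P$ exceeds its value at the centroid by at least $1/k$ times this difference. The coordinates of the centroid add up to $1$. Summing over $v$, we obtain
\[
\sum_v\gamma_v\mu(I,d,\omega_v)\ge\theta+\frac1{8k^3}-\delta=\theta+2\delta,
\]
and the claim follows from \eqref{tw}.

Finally, at most $k^{O(1)}$ of our indices have $n\Gamma\le1$, by Lemma \ref{small} or by \eqref{adm}. Since the indices at least double each time, \eqref{tw} and Lemma \ref{roth} leave only $k^{O(1)}$ indices which are not bad.
\end{proof}

A \emph{split} of $Z$ is a pair of subsets $Z_1,Z_2$, its \emph{parts}, such that the number $\min Z_2-\max Z_1$ is positive and at least $q$ times the diameter of each part.

\begin{lema}\label{split}
There is $K=q\exp(O((\log k)^2))$ with the following property. If a nonzero sequence vanishes on an admissible set $Z$ with $\#Z\ge2K$, then $Z$ has a split whose parts have at least $\#Z/K$ elements each.
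\end{lema}

\begin{proof}
Let $s=\lceil\#Z/K\rceil$. Take a subset $Z'$ with $s$ elements and least diameter $L$, and assume that $0\in Z'$. At most $5qs$ elements of $Z$ have $|n|\le2qL$.

Let $x=2^jqL$ with $j\ge1$. If one of the intervals $\pm(x,2x]$ contains $2qs$ elements of $Z$, then $s$ of them lie in an interval of length $x/(2q)$, and they form a split with $Z'$. Otherwise, each of these intervals contains fewer than $2qs$ elements. By Lemma \ref{lac}, only $\exp(O((\log k)^2))$ of them meet $Z$. For suitable $K$, this contradicts the definition of $s$.
\end{proof}

\subsection{Random bases}

\begin{lema}\label{bases}
Let $(\phi_i)_{i\in\Omega}$ be a finite family of vectors in a space of dimension $c\ge1$, such that each proper subspace contains at most $1\%$ of them. Let $e\ge1$. There are a set $\Omega^\circ$ containing at least $90\%$ of $\Omega$, and a collection $\mathcal B$ of at most $2c^2\#\Omega$ bases $B\subseteq\Omega$, with the following property. If $S\subseteq\Omega$ and its complement each contain at least $(30e^2/c)\#\Omega$ elements of $\Omega^\circ$, then
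\[
\#(B\cap S)-\#(B'\cap S)>2e\qquad\text{for some }B,B'\in\mathcal B .
\]
\end{lema}

\begin{proof}
Draw $i_1,i_2,\ldots$ independently and uniformly from $\Omega$. Form a basis $B$ by keeping each term whose vector is not in the span of the earlier ones. Let $j$ be the last term kept, and let $\mathcal H$ be the hyperplane spanned by the others. Let $\Omega^\circ$ be the set of $i$ with $\Pr(\phi_i\in\mathcal H)\le0.1$. By Markov's inequality, it contains at least $90\%$ of $\Omega$.

Let $S$ be as in the statement. By symmetry, we may assume that $\#S\le\#\Omega/2$. Then $\Pr(j\in S)\le0.5/0.99<0.51$. Put $F=\#(B\cap S)$. Let $\chi_t$ be the indicator of the event $i_t\in S\cap\Omega^\circ$, and let $\rho\ge30e^2/c$ be its mean.

For $t\le c$, let $F_t$, $j_t$ and $\mathcal H_t$ be defined by the sequence with $i_t$ deleted. They are independent of $i_t$ and distributed as $F$, $j$ and $\mathcal H$. Putting $i_t$ back either leaves the basis unchanged or replaces one of its members by $i_t$. So $F\ge F_t$ when $\chi_t=1$. If $\phi_{i_t}\notin\mathcal H_t$, the member replaced is $j_t$. Hence
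\[
\operatorname{Cov}(F,\chi_t)=\mathbb E\big((F-F_t)\chi_t\big)\ge(1-0.1-0.51)\rho=0.39\rho .
\]
The $\chi_t$ are independent, so Bessel's inequality gives $\operatorname{Var}F\ge0.15c\rho\ge4.5e^2$. As $0\le F\le c$, two independent copies of $F$ differ by more than $2e$ with probability at least $5/c^2$. Now take $c^2\#\Omega$ independent pairs of bases, and use the union bound over all $S$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Let $M(w)$ be the supremum of $\#Z$ over the admissible sets $Z$ on which some nonzero sequence vanishes whose roots have total multiplicity at most $w$. Put $M(w)=0$ for $w<1$. We shall prove that, for $1\le w\le k$,
\begin{equation}\label{rec}
M(w)\le K^{s(w)}\max\{M(0.999w),q\},\qquad s(w)\ll w^{2/3}(\log k)^{4/3}+(\log k)^4 .
\end{equation}

Take such a set $Z$ and such a sequence, and keep only its roots. We may assume that their total multiplicity is $w$. Call a subset of $Z$ \emph{large} if it has more than $\max\{M(0.999w),q\}$ elements. Then
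\begin{equation}\label{star}
\begin{gathered}
\text{the roots of a nonzero sequence vanishing on a large set}\\
\text{have total multiplicity greater than }0.999w.
\end{gathered}
\end{equation}
If $\#Z$ exceeds the bound in \eqref{rec}, we can apply Lemma \ref{split} $s(w)$ times in succession, passing each time to a part of our choice, and all the parts will be large. We show that this is impossible. For $Z'\subseteq Z$, let $U(Z')$ be the space of sequences vanishing on $Z'$, and let $c(Z')$ be its dimension. Thus $1\le c(Z')\le w$.

\subsection{Making the heights comparable}

Let $H$ be the least number for which there is a root $\alpha_0$ such that the roots with $h(\alpha/\alpha_0)\le H$ have total multiplicity at least $w/2$. We assume that $\alpha_0=1$, and call these roots \emph{central}.

Split $Z$. If a part $Z'$ has $c(Z')\ge\frac32c(Z)$, replace $Z$ by it and repeat. After $O(\log k)$ steps we reach a split for which $U=U(Z)$ and $U_i=U(Z_i)$ satisfy $\dim(U_1+U_2)<2\dim U$. Translate so that $\max Z_1=0$, and let $N=\min Z_2$. Let $U^+$ consist of the sequences in $U_1+U_2$ with no central root. By \eqref{star}, $U^+\cap U=0$, so $\dim U^+<\dim U$.

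Order the roots by increasing height. For a space $V$ of sequences, let $V^\alpha$ consist of those with no root after $\alpha$, and let $\gr_\alpha V$ be the space of their coefficients $P_\alpha$. Since $\dim V=\sum_\alpha\dim\gr_\alpha V$, there is a root $\alpha$ with $\dim\gr_\alpha U^+<\dim\gr_\alpha U$. We claim that
\begin{equation}\label{out}
h(\alpha)\le k^{O(1)}\big(H+\lambda(N)/N\big).
\end{equation}

We may assume that $\alpha$ is not central. Use the coefficients of the polynomials as coordinates. The spaces $U_1^\alpha$ and $\tilde U_2=\{(\beta^NP_\beta)_\beta:(P_\beta)_\beta\in U_2^\alpha\}$ have height at most $k^{O(1)}(Nh(\alpha)/q+\lambda(N))$, as one sees from their defining equations. Take the pairs $((P_\beta),(\tilde P_\beta))\in U_1^\alpha\times\tilde U_2$ with $\tilde P_\beta=\beta^NP_\beta$ for all central $\beta$, and let $\mathcal E$ be the space of their components $(P_\alpha,\tilde P_\alpha)$. By (H1),
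\[
1+h(\mathcal E)\le k^{O(1)}\big(Nh(\alpha)/q+\lambda(N)+NH\big).
\]
Put $\mathcal E_x=\{P:(P,xP)\in\mathcal E\}$. Subtracting the two sequences of a pair shows that $\mathcal E_0\subseteq\gr_\alpha U^+$, while $\gr_\alpha U\subseteq\mathcal E_{\alpha^N}$. So the linear system defining $\mathcal E_x$ has smaller rank at $x=\alpha^N$ than at $x=0$. Then $\alpha^N$ is a root of a minor which is a nonzero polynomial in $x$. This gives $Nh(\alpha)\le k^{O(1)}(1+h(\mathcal E))$, and \eqref{out} follows from the choice of $q$.

Thus $U$ contains a nonzero sequence all of whose roots satisfy \eqref{out}. Suppose that $NH<\lambda(N)$. In the simple case, Lemma \ref{small} gives $\#Z_1\le k^{O(1)}$. Otherwise, \eqref{adm} shows that this sequence has only one root, so $\#Z_1\le k$. Both are impossible, since $Z_1$ is large. Therefore $H>0$ and $h(\alpha)\le k^{O(1)}H$.

We now discard the non--central roots which come after $\alpha$, and define $U(Z')$ and $c(Z')$ by means of the remaining roots. We still have $c(Z)\ge1$. The remaining roots have height at most $k^{O(1)}H$ and, by \eqref{star}, total multiplicity greater than $0.999w$.

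\subsection{Coordinates and a gap principle}

Choose an element of $Z$ as the origin. Let $\Omega$ be the set of triples $i=(\alpha,j,t)$, where $\alpha$ is a root, $j$ runs from $1$ to its multiplicity, and $1\le t\le1000k$. Write $\alpha_i=\alpha$ and $l_{i,v}=\log|\alpha_i|_v$, and let $\ba$ be the diagonal matrix with entries $\alpha_i$. We embed the sequences in $\Qb^\Omega$ by taking $P_\alpha(t)$ as the $i$th coordinate. By \eqref{star} and the definition of $H$, the following hold for any choice of origin.
\begin{enumerate}
\item[$(a)$] If $Z'$ is large, a nonzero vector of $U(Z')$ vanishes on at most $1\%$ of $\Omega$. Equivalently, a proper subspace of $U(Z')^*$ contains at most $1\%$ of the coordinate functionals.
\item[$(b)$] At least half of the coordinates are central, that is, have $h(\alpha_i)\le H$.
\item[$(c)$] For each $i$, at most $51\%$ of the $i'\in\Omega$ have $h(\alpha_{i'}/\alpha_i)<H$.
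\end{enumerate}
Put $W(Z')=U(Z')^\perp$. This is the space of linear relations among the coordinate functionals on $U(Z')$.

Consider a split with large parts $Z'\ni0$ and $Z''$, in either order, and let $N\in Z''$. In the simple case, Lemma \ref{small} gives $H\diam Z'\ge1$. Together with \eqref{adm}, this shows in all cases that $|N|H\ge q\lambda(|N|)$. The equations defining $U(Z')$ and $\ba^NU(Z'')$, and (H1), then give
\begin{equation}\label{ht}
1+h(W(Z'))+h\big(\ba^{-N}W(Z'')\big)\le k^{O(1)}|N|H/q .
\end{equation}

\begin{lema}\label{gap}
If a split of $Z_0\subseteq Z$ has large parts, then one part $Z'$ has $c(Z')>c(Z_0)$.
\end{lema}

\begin{proof}
Otherwise, both parts have the same space $U$. A nonzero $u\in U$ of minimal support spans the intersection of $U$ with a coordinate subspace. By \eqref{ht}, $h(u)+h(\ba^Nu)<|N|H$. Hence $h(\alpha_i/\alpha_{i'})<H$ for all $i,i'$ in the support of $u$. This contradicts $(a)$ and $(c)$.
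\end{proof}

\subsection{A gain of many dimensions}

\begin{lema}\label{key}
There are absolute constants $C_2,C_3$ with the following property. Let $e\ge1$ be an integer and $\ell=\lceil C_2e(\log k)^3\rceil$. Suppose that $Z_0\subseteq Z$ has $c(Z_0)>C_3e^3(\log k)^4$, and that Lemma \ref{split} can be applied $5\ell$ times in succession, starting from $Z_0$, with all parts large. Then the parts can be chosen so that $c(Z_{5\ell})>c(Z_0)+3e\ell$.
\end{lema}

\begin{proof}
At step $t$ we split $Z_{t-1}$, keep one part $Z_t$, and call the other $Z'_t$. The step is \emph{tight} if both parts have $c\le c(Z_{t-1})+e$. At the tight steps we keep the left part and the right part alternately. At the other steps we keep a part which gains more than $e$ dimensions.

Suppose that the total gain is at most $E=3e\ell$. Then at least $\ell$ steps of each of the two tight kinds occur. Dropping some initial steps, we assume that the first step is tight. Let $Z_*$ be the last set, and take the origin in it. Choose $N_t\in Z_t'$, so that $|N_{t+1}|\le|N_t|/q$. Write $c=c(Z_0)$, $W_t=W(Z_t)$ and $W_t'=W(Z_t')$. At a tight step, $W_t$ and $W_t'$ have codimension at most $e$ in $W_{t-1}$. We shall prove that $c\ll e^3(\log k)^4$, with a constant independent of $C_3$, which is a contradiction.

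\medskip
\emph{Step 1: at each place, most roots have almost the same size.} Apply Lemma \ref{bases} to the coordinate functionals on $U(Z_0)$. Put $\rho=30e^2/c\le1/10$. Let $l_v^-$ and $l_v^+$ be the $\lceil\rho\#\Omega\rceil$th smallest and largest of the $l_{i,v}$ with $i\in\Omega^\circ$. We claim that
\begin{equation}\label{bulk}
\sum_v(l_v^+-l_v^-)\le H/10 .
\end{equation}

Let $N=N_1$. For $B\in\mathcal B$, a vector of $W_0$ is determined by its coordinates outside $B$. By (H1) and \eqref{ht}, there are $C_v\ge1$ with $\sum_v\log C_v\le k^{O(1)}|N|H/q$ such that
\[
\|x\|_v\le C_v\max_{i\notin B}|x_i|_v\qquad\text{for all }B\in\mathcal B\text{ and }x\in W_1\cup\ba^{-N}W_1' .
\]
Consider two consecutive values of the $l_{i,v}$ in $[l_v^-,l_v^+]$. Let $\xi<\xi'$ be the corresponding values of $|\alpha_i^N|_v$, and let $S=\{i:|\alpha_i^N|_v\ge\xi'\}$. Take $B,B'$ as in Lemma \ref{bases}. The sets $S\setminus B$ and $(\Omega\setminus S)\setminus B'$ have together fewer than $\#\Omega-c-2e\le\dim(W_1\cap W_1')$ elements. So some nonzero $x\in W_1\cap W_1'$ vanishes on both. With $x'=\ba^{-N}x$, we get
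\[
\|x\|_v\le C_v\xi\|x'\|_v,\qquad\|x'\|_v\le C_v\|x\|_v/\xi' .
\]
Hence the two consecutive values differ by at most $2\log C_v/|N|$. Adding over all gaps and all places gives \eqref{bulk}.

\medskip
\emph{Step 2: the heights come from a few extreme roots.} Let $g_{i,v}$ be the distance from $l_{i,v}$ to $[l_v^-,l_v^+]$, and let $g_i=\sum_vg_{i,v}\le k^{O(1)}H$. If $g_i,g_{i'}<H/2$, then $h(\alpha_i/\alpha_{i'})<H$ by \eqref{bulk}. By $(c)$, the elements of $\Omega^\circ$ with $g_i\ge H/2$ make up at least $39\%$ of $\Omega$.

Among them choose a basis $A$ of $U(Z_0)^*$, drawing each element uniformly from those outside the span of the previous ones. For a given $v$, each draw has $g_{i,v}>0$ with conditional probability at most $2\rho/0.38\le6\rho$. So this happens at least $J$ times with probability at most $(180e^2)^J/J!$. Taking expectations, we find $J\ll e^2\log k$ and a choice of $A$ such that the places where it happens at least $J$ times contribute at most $H$ to $\sum_{i\in A}g_i$.

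At each place, the central coordinates with $l_{i,v}\ge l_v^-$ make up at least $30\%$ of $\Omega$. Hence $\sum_v\max\{0,l_v^-\}\le4H$, and likewise $\sum_v\max\{0,-l_v^+\}\le4H$.

Let $A'\subseteq A$ have at least $c/2$ elements; it will be chosen in Step 3. Let $G^\pm(j)$ be the sum over $v$ of the $j$th largest of the numbers $\max\{0,\pm l_{i,v}\}$, for $i\in A'$. The preceding remarks give
\begin{equation}\label{count}
\frac{cH}4\le\sum_{i\in A'}g_i\le9JH+\sum_{\pm}\big(3e\,G^\pm(1)+J\,G^\pm(3e)\big).
\end{equation}

\medskip
\emph{Step 3: short vectors in a fixed space.} The coordinates in $A$ remain independent on $U(Z_*)$. Extend $A$ to a basis of $U(Z_*)^*$ by at most $E$ central coordinates. Then add $r=\lceil10e\log k\rceil$ further central coordinates, drawn at random without repetition. Call the resulting set $\Omega_1$. The space
\[
Y=W(Z_*)\cap\Qb^{\Omega_1}
\]
has dimension $r$ and is contained in every $W_t$.

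A set $S\subseteq A$ of $3e$ coordinates is linearly independent on $Y$ if the functionals in $\Omega_1\setminus S$ span $U(Z_*)^*$. By $(a)$ and $(b)$, each draw avoids a given proper subspace with probability at least $1/2$. So the probability of failure for some $S$ is at most $k^{3e}(r+1)^{3e}2^{-r}<1$. We may therefore assume that
\begin{equation}\label{indep}
\text{any $3e$ coordinates in $A$ are linearly independent on $Y$.}
\end{equation}

Let $t$ be a tight step, $N=N_t$ and $Y'=\ba^{-N}W_t'\cap\Qb^{\Omega_1}$. Consider
\[
\mathcal X=\{(y,y')\in Y\times Y':\ y_i=\alpha_i^Ny_i'\text{ for all }i\in\Omega_1\setminus A\}.
\]
For $(y,y')\in\mathcal X$, the vector $y-\ba^Ny'$ lies in $W_0$ and is supported on $A$, so it is zero. Thus $\mathcal X$ is isomorphic to $Y\cap W_t'$, which has dimension at least $r-e$. On the other hand, the definition of $\mathcal X$ uses at most $E+r\le2E$ equations $y_i=\alpha_i^Ny_i'$, each of height at most $|N|H$. By (H1), \eqref{ht} and (H2), $\mathcal X$ has a basis whose heights add up to at most $3E|N|H=e\Theta|N|$, where
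\[
\Theta=9\ell H .
\]
Fewer than $e$ of these heights exceed $\Theta|N|$. So there are $r-2e$ independent vectors $y\in Y$ for which
\begin{equation}\label{short}
h\big((y,\ba^{-N}y)\big)=\sum_v\max_i\big(\log|y_i|_v+\max\{0,-Nl_{i,v}\}\big)
\end{equation}
is at most $\Theta|N|$, and for which these quantities add up to at most $e\Theta|N|$.

By \eqref{indep}, at most $2e$ coordinates in $A$ vanish on all these vectors. Normalize the pairs by (H3), and take a suitable combination with integer coefficients of size at most $k$. This gives $y^{(t)}\in Y$, with at most $2e$ zero coordinates in $A$, for which \eqref{short} is at most $2\Theta|N|$.

Let $m\ll\log k$ and $Q=k^{O(1)}$ be given by Lemma \ref{roth} for $Y$, with $\delta=1/4$, $\tau=1/(2r)$ and $T=k$. The numbers $|N_t|$ decrease by a factor at least $k$ at each step, and $m^2r\ll e(\log k)^3$. So, for large $C_2$, we can select $m$ tight steps with $N_t>0$ such that consecutive values have ratio at least $Q^{mr}$ and
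\begin{equation}\label{far}
|N_t|H\ge Q^{mr}(1+h(Y)).
\end{equation}
Here we bound $h(Y)$ by \eqref{ht} at the last step. Select $m$ tight steps with $N_t<0$ in the same way. Let $A'$ consist of the coordinates in $A$ at which none of the $2m$ selected vectors $y^{(t)}$ vanishes. Then $\#A'\ge c-4em\ge c/2$.

\medskip
\emph{Step 4: $G^\pm(3e)\le2\Theta$.} Take a selected step with $N>0$, and let $\psi$ be the exterior product of its $r-2e$ vectors. For each $v$, let $S_v$ consist of $3e$ coordinates in $A'$ with the largest values of $\max\{0,-l_{i,v}\}$. By \eqref{indep}, $S_v$ extends to a system of $r$ coordinates on $Y$. In this system, every maximal minor of our vectors involves at least $e$ coordinates from $S_v$.

There are at most $k^{3e}$ sets $S_v$. By (H1) and \eqref{far}, the changes of coordinates and the numbers of terms in the minors contribute at most $k^{3e+O(1)}(1+h(Y))\le NH$ to $h(\psi)$. Therefore \eqref{short} gives
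\[
0\le h(\psi)\le e\Theta N-eN\,G^-(3e)+NH,
\]
and $G^-(3e)\le2\Theta$. A step with $N<0$ gives the same bound for $G^+(3e)$.

\medskip
\emph{Step 5: $G^\pm(1)\le16r\Theta$.} Suppose that $\Gamma:=G^-(1)>16r\Theta$. For each $v$, choose $i(v)\in A'$ maximizing $\max\{0,-l_{i,v}\}$, and call this maximum $\Gamma\gamma_v$. Let $\omega_v$ be the $i(v)$th unit vector.

For a selected step with $N_t>0$, \eqref{short} gives $h_{N_t\Gamma}(y^{(t)})\le2\Theta N_t\le N_t\Gamma\tau/4$. The coordinate $x_{i(v)}$ does not vanish at $y^{(t)}$. So Lemma \ref{half} gives $\mu(I,d,\omega_v)\ge\tau/2$ for every $I$ centered at $y^{(t)}$, on extending a monomial basis of the subspace in that lemma. Thus $y^{(t)}$ is $N_t\Gamma$--exceptional. As $\Gamma\ge H$, this contradicts Lemma \ref{roth}. The steps with $N_t<0$ bound $G^+(1)$ in the same way.

\medskip
Inserting Steps 4 and 5 in \eqref{count}, we get $c\ll(er+J)\ell\ll e^3(\log k)^4$. This proves the lemma.
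\end{proof}

\subsection{Conclusion}

While $c\le C_3(\log k)^4$, we gain at least one dimension per split by Lemma \ref{gap}. Afterwards we apply Lemma \ref{key} repeatedly, each time with the largest permitted $e$. Since $e\gg(c/(\log k)^4)^{1/3}$ and $3e\ell\le c$, the dimension passes from $c$ to at least $2c$ in $O(c^{2/3}(\log k)^{4/3})$ splits. So after $O(w^{2/3}(\log k)^{4/3}+(\log k)^4)$ splits we reach $c>w$, which is impossible. This proves \eqref{rec}. Iterating it, we obtain
\begin{equation}\label{final}
M(k)\le\exp\big(O(k^{2/3}(\log k)^4)\big).
\end{equation}
Since $k$ is only an upper bound for the order, small orders are covered by enlarging $C$.

For item $(i)$, write $u_n=\sum b_\alpha\alpha^n$, and consider the irreducible variety with coordinate ring $\Qb[b_\alpha^{\pm1},\alpha^{\pm1}]$. Its complex points at which every nonconstant quotient $\alpha/\alpha'$ has modulus different from $1$ form a nonempty open set in the usual topology. This set contains an algebraic point. Specializing there gives a nonzero, simple, non--degenerate algebraic sequence which vanishes on $\mathcal Z({\bf u})$. So \eqref{final} applies.

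For item $(ii)$, the quotients of the roots have degree at most $k^2D$. By (H6), they have height $\gg(k^2D)^{-2}$. Hence \eqref{adm} holds for all $N\ge N_0$, for some integer $N_0\ll(qk^4D^2)^{3/2}$. Every finite subset of $\mathcal Z({\bf u})$ in one residue class modulo $N_0$ is admissible. Therefore $\#\mathcal Z({\bf u})\le N_0M(k)$, and Theorem \ref{T1} is proved.

\section{Proof of Theorem \ref{T2}}

\subsection{The upper bound}

Let ${\bf u}$ be rational of order at most $k$. Call two roots \emph{equivalent} if their quotient is a root of unity. Order the irreducible factors over $\Q$ of the characteristic polynomial by increasing degree. For a factor $f$ of degree $d$, fix a root $\alpha$, and let $O$ be the set of roots of $f$ equivalent to $\alpha$. Let $\beta$ be a root equivalent to $\alpha$, taken from the earliest possible factor. Let $m_f$ be the least common multiple of the orders of $\alpha'/\alpha$ for $\alpha'\in O\cup\{\beta\}$, and let $m$ be the least common multiple of all the $m_f$. By conjugation, any two equivalent roots have the same $m$th power.

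Each quotient $\alpha'/\alpha$ has degree at most $d^2$. So its order is at most $2d^4$, and every prime power dividing this order is at most $2d^2$. Thus the factors with $d\le k^{1/3}$ contribute $\exp(O(k^{2/3}))$ to $m$.

There are at most $k^{2/3}$ other factors. For one of them, let $m_0$ be the least positive integer such that $x\mapsto x^{m_0}$ is constant on $O$. The automorphisms of $\Qb$ preserving $O$ act transitively on it. So, for a prime $p\mid m_0$, the nonconstant map $x\mapsto x^{m_0/p}$ has fibers of equal size on $O$. Hence, for at least half of the $\alpha'\in O$, the order of $\alpha'/\alpha$ contains the full power of $p$ dividing $m_0$. There are at most $2k^2$ such primes, so $O(\log k)$ elements $\alpha'$ account for all of them. This gives $\log m_f\ll(\log k)^2$.

We conclude that $\log m\ll k^{2/3}(\log k)^2$. Each of the $m$ rational sequences $(u_{mn+j})_{n\in\Z}$, for $0\le j<m$, is either zero or non--degenerate of order at most $k$. The upper bound now follows from item $(ii)$ of Theorem \ref{T1}.

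\subsection{The lower bound}

We use the familiar construction by sums of periodic sequences with prime periods. Let $u_n$ be the number of primes $p\le x$ dividing $n$. Its order is at most $\sum_{p\le x}p\sim x^2/(2\log x)$, so we can take $x\sim\sqrt{k\log k}$. Its zeros are the integers coprime to $P=\prod_{p\le x}p$.

An infinite arithmetic progression of zeros has difference divisible by $P$, so it lies in a single residue class modulo $P$. Each of the $\varphi(P)$ classes of zeros needs at least one such progression. Therefore $A(k)\ge\varphi(P)=\exp((1+o(1))x)$, and Theorem \ref{T2} is proved.

\end{document}
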